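\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathsf H}
\newcommand{\ol}{\overline}

\begin{document}

\title[The sharp dimension for the $\sigma_k$-Yamabe equation]
{The sharp dimension for blow-up in the $\sigma_k$-Yamabe equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge2$ we find an explicit dimension $N(k)$ with the following property. If $2k<n<N(k)$, the admissible solutions of the $\sigma_k$-Yamabe equation form a compact set on every closed manifold that is not conformally round. If $n\ge N(k)$, compactness fails for a smooth metric on $\Sn$. In particular $N(2)=27$, and $N(k)=2k+8$ for $k\ge28$. For $k=2$ and $n\ge27$, blow-up occurs on every manifold that carries an admissible metric, with any prescribed number of bubbles. The equation degenerates in the neck of a bubble, and we treat that region by one-sided inequalities only.
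\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold with Schouten tensor
\[
 A_g=\frac1{n-2}\Bigl(\Ric_g-\frac{R_g}{2(n-1)}g\Bigr).
\]
Write $\Gamma_k$ for the cone of symmetric matrices on which $\sigma_1,\dots,\sigma_k$ are positive, and call $g$ \emph{admissible} if $g^{-1}A_g\in\Gamma_k$. The $\sigma_k$-Yamabe equation, introduced by Viaclovsky \cite{V}, is
\begin{equation}\label{eq:main}
 \sigma_k(\tilde g^{-1}A_{\tilde g})=2^{-k}\binom nk,\qquad \tilde g\in[g]\ \text{admissible}.
\end{equation}
The constant is that of the unit sphere.

For $k=1$, the solutions form a compact set when $n\le24$ and $[g]$ is not round, by Khuri--Marques--Schoen \cite{KMS}. Brendle and Brendle--Marques \cite{B,BM} showed that this fails for $n\ge25$. For $k\ge2$, compactness away from the sphere is known on locally conformally flat manifolds \cite{LL1} and for $n\le2k$ \cite{CGY,GV,LN}. Deng, Lu and Wei \cite{DLW} recently found a counterexample for $k=2$ and $n\ge27$: an antipodally invariant metric on $\Sn$ whose solutions develop two bubbles. Deng and Lu \cite{DL} then expanded the associated Green's functions, with a view to compactness. To our knowledge, no compactness theorem for general metrics was available when $2\le k<n/2$, and no counterexample when $k\ge3$.

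There are two obstacles. The linearized equation loses uniform ellipticity in the neck that joins a bubble to the manifold. In addition, for $k\ge3$ the equation is not variational on a general background, so there is no reduced energy.

Define $N(k)$ by
\[
\begin{array}{c|cccccccc}
k&2,3&4&5,6&7,8,9&10,11&12,\dots,25&26,27&\ge28\\\hline
N(k)&27&28&29&2k+16&35&2k+12&63&2k+8
\end{array}
\]
Our main result shows that this is the exact threshold.

\begin{theorem}[Sharp dimension]\label{thm:sharp}
Let $k\ge2$ and $n>2k$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $n<N(k)$ and $(M^n,g)$ is not conformally diffeomorphic to the round sphere, then the set of solutions of \eqref{eq:main} is compact in $C^\infty$.
\item If $n\ge N(k)$, there is a smooth metric $g$ on $\Sn$, not locally conformally flat, with solutions $g_\nu=v_\nu^2g$ of \eqref{eq:main} such that $\sup v_\nu\to\infty$, $\Vol(g_\nu)<|\Sn|$ and $\Vol(g_\nu)\to|\Sn|$.
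\end{enumerate}
\end{theorem}

Apart from some endpoint dimensions, the manifold and the number of bubbles can be prescribed.

\begin{theorem}[Any manifold, any number of bubbles]\label{thm:many}
Assume that $n>N(k)$, or that $n=N(k)$ and $k\in\{2,\dots,6,10,11,26,27\}$. Let $M^n$ carry an admissible metric, and let $(\ell_\nu)$ be any sequence of positive integers. Then $M$ has a smooth admissible metric $g$, not locally conformally flat, with solutions $g_\nu=v_\nu^2g$ of \eqref{eq:main} such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $0<\ell_\nu|\Sn|-\Vol(g_\nu)\to0$;
\item there are $\ell_\nu$ disjoint balls, with radii tending to zero, each of $g_\nu$-volume $|\Sn|+o(1)$. In particular $\sup v_\nu\to\infty$.
\end{enumerate}
\end{theorem}

Thus the dimension $27$ of \cite{DLW} is optimal. For $k=2$, the choice $\ell_\nu=2$ gives blow-up just below the two-bubble level, as in \cite{DLW}. The choice $\ell_\nu=1$ gives blow-up below the level of one sphere, and $\ell_\nu\to\infty$ gives unbounded volume. Related examples for $k=1$ are due to Marques \cite{M} and Gong--Li \cite{GL}. Part (i) of Theorem~\ref{thm:sharp} uses the positive mass theorem in the dimension concerned.

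We now outline the proofs. A bubble of scale $\lambda$ feels two effects. The Taylor polynomial of the metric acts through a quadratic Kazdan--Warner form $\K$, and the neck contributes a term of order $\lambda^{n-2k}$ with a fixed sign. Hence only polynomials of degree at most $(n-2k)/2$ matter, and $N(k)$ is the first dimension in which $\K$ changes sign on them.

For compactness we keep the overall plan of \cite{KMS}, namely a quadratic form, Weyl vanishing and positive mass. We do not classify blow-up points. Instead we average the logarithm of the conformal factor over spheres around its maximum point. All nonlinear terms in the neck then have a favorable sign and can be dropped.

For blow-up we use the polynomial perturbations of \cite{B,BM}. The Lyapunov--Schmidt reduction of \cite{DLW} is replaced by barriers and a fixed-point theorem, and we adjust the coefficients of the metric rather than the parameters of the bubble. The neck barrier is a connected-sum construction in the spirit of \cite{GLW}. In the endpoint dimensions excluded from Theorem~\ref{thm:many}, we use a fixed top-degree term that is invariant along a line. This device is due to Gong, Li and Matos \cite{GLM} for $k=1$.

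Section~2 fixes notation and computes first variations. Section~3 studies $\K$, and Section~4 proves compactness. Section~5 builds the metrics and barriers, and Section~6 completes the construction. The numerical part of the sign computation is in Appendix~A.

\section{Background geometry}

Throughout, $k\ge2$ and $n>2k$. Put
\[
 F(A)=2\Bigl(\sigma_k(A)\big/\tbinom nk\Bigr)^{1/k},\qquad F(g)=F(g^{-1}A_g),\qquad J_g=\tr(g^{-1}A_g),
\]
so that \eqref{eq:main} reads $F(\tilde g)=1$. On $\Gamma_k$ the function $F$ is concave and homogeneous of degree one, hence superadditive and monotone. Also $F(A)\le\frac2n\tr A$ and $|A|<\tr A$ there. With $\tau=\frac{k-1}{n-1}$, and $B^\circ$ denoting the trace-free part of $B$,
\begin{gather}
 A_{e^{-2w}g}=A_g+\nabla^2w+dw\otimes dw-\tfrac12|dw|^2g,\label{eq:conf}\\
 F(\tfrac12I+B)=1+\tfrac2n\bigl(\tr B-\tau|B^\circ|^2\bigr)+O(|B|^3).\label{eq:taylor}
\end{gather}

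We quote three results.
\begin{itemize}
\item[(E)] \emph{Local estimates} \cite{GW,C}. Let $e^{-2w}g$ be admissible on a ball, with $F(g^{-1}A_{e^{-2w}g})=\varphi(x,w)$. On the half ball, $|dw|+|\nabla^2w|$ is bounded in terms of $g$ and of bounds for $\varphi$ and its first two derivatives along the graph of $w$. If also $|w|\le C$ and $\varphi\ge c>0$, the Evans--Krylov and Schauder estimates give higher bounds.
\item[(L)] \emph{Liouville theorem} \cite{LL2}. A solution of \eqref{eq:main} on all of $\mathbb R^n$ has the form $4\lambda^2(\lambda^2+|x-x_0|^2)^{-2}dx^2$.
\item[(M)] \emph{Positive mass theorem.} Let $(M,g)$ have positive Yamabe invariant and not be conformally round, and let $G$ be a Green's function of the conformal Laplacian. If $G^{4/(n-2)}g$ is asymptotically flat of order greater than $(n-2)/2$, its ADM mass is positive. See \cite{SY} for $n\le7$ and \cite{BW} for all $n$, together with the usual density and rigidity arguments \cite{LP}.
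\end{itemize}

\medskip\noindent\textbf{Cylindrical coordinates.}
Write $x=e^t\theta$, $y=e^{-t}$, $T=\tanh t$ and $S=\cosh^{-2}t$. The round metric on $\Sn$ is $S(dt^2+g_\theta)$, with Laplacian $\Delta$ and with poles $o$ at $t=-\infty$ and $\infty$ at $t=+\infty$. A bar denotes the mean over $\theta$, and a prime denotes $\partial_t$.

For a family $h(t)$ of trace-free symmetric tensors on $\mathbb S^{n-1}$, put
\[
 g_h=S\,(dt^2+e^hg_\theta).
\]
Let $\|h\|$ be the cylindrical $C^2$ norm of $h$ along the slice at height $t$. Since $\det e^h=1$, the metric $g_h$ has the round volume form, $\Delta_{g_h}=\Delta$ on functions of $t$, and $\ol{\Delta_{g_h}w}=\Delta\ol w$. For $\|h\|\le1$,
\begin{equation}\label{eq:gh}
 |g_h^{-1}A_{g_h}-\tfrac12I|\le CS^{-1}\|h\|,\qquad
 J_{g_h}=\frac n2+S^{-1}\Bigl(\frac{\dv\dv h}{2(n-1)}+O(\|h\|^2)\Bigr).
\end{equation}
The linear term has mean zero on every slice.

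For $\gamma\in(n-3,n-2)$ put $\omega=(1+e^{2t})^{\gamma/2}$. Given $C_0$, there is $\delta>0$ such that
\begin{equation}\label{eq:omega}
 \Delta\omega+C_0\,\omega\le-c\,y^{-2}\omega\qquad\text{on }\{y\le\delta\}.
\end{equation}

\medskip\noindent\textbf{Polynomial perturbations.}
Let $\mathcal V_d$ be the space of symmetric matrix fields $H=\sum_{j=2}^dH_j$, where $H_j$ is a homogeneous polynomial of degree $j$, $\tr H=0$ and $H(x)x=0$. As in \cite{KMS}, $H$ is an orthogonal sum of terms $\phi(t)Z(\theta)$. Here $Z$ is a tensor harmonic of degree $s\ge2$, and $\phi$ is a combination of exponentials $e^{jt}$, $j\le d$, with all $j$ of one parity. With $\Lambda=s(s+n-2)$, there are three types:
\begin{itemize}
\item \emph{tensor}: $\dv Z=0$, $(\nabla^*\nabla+2)Z=\Lambda Z$, and $j\in\{s,s+2,\dots\}$;
\item \emph{vector}: $Z=L_Xg_\theta$ with $\dv X=0$, and $j\ge3$;
\item \emph{scalar}: $Z=(\nabla^2Y)^\circ$ with $-\Delta_\theta Y=\Lambda Y$, and $j\in\{s+2,s+4,\dots\}$.
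\end{itemize}
The ranges of $j$ hold because the Cartesian components of a harmonic of tensor type are spherical harmonics of degree $s$, because $H_2$ is divergence-free, and because $\partial_a\partial_b(H_j)_{ab}$ is a polynomial of degree $j-2$.

Let $2d\le n-4$, and let $\dot J(H)$ be the linear term in \eqref{eq:gh}. It contains only $\theta$-harmonics of degree at least two. Separation of variables gives a unique solution $W=W_H$ of
\[
 (\Delta+n)W=-\dot J(H)
\]
that contains only such harmonics, is regular at $o$, and is $O(e^{dt})$ at $\infty$. It vanishes to second order at $o$. The metrics $g^\eps=e^{-2\eps W}g_{\eps H}$ then satisfy
\[
 A_{g^\eps}=\tfrac12g^\eps+\eps B+O(\eps^2),\qquad J_{g^\eps}=\tfrac n2+\eps^2J_2+O(\eps^3)
\]
locally, and $B$ is trace-free and divergence-free on the round sphere.

\begin{lemma}[First variation]\label{lem:first}
Let $H=\phi Z$. In a cylindrical frame the following hold.
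\begin{enumerate}[label=\textup{(\roman*)}]
\item For the tensor type, $-2(n-2)B=(\phi''-(n-2)T\phi'-\Lambda\phi)Z$.
\item For the vector type, $-2(n-2)B$ has tangential part $(\phi''-(n-2)T\phi')Z$ and mixed part $-\phi'\dv Z$.
\item For the scalar type, $B(\partial_t,\partial_t)=u(t)Y$, and $\mathcal D\phi=-c\,\mathcal Nu$ with $c>0$, where
\[
 \mathcal D=\partial_t^2-\tfrac{\Lambda}{n-1},\qquad \mathcal N=\partial_t^2-(n-2)T\partial_t-\Lambda-(n-2)S.
\]
Moreover $u=\chi\cosh t$, where $\chi$ is a combination of $e^{jt}$ with $j\in\{s+1,s+3,\dots\}$, and the top exponent of $\chi$ is one less than that of $\phi$.
\end{enumerate}
Finally, let $0\ne H_j\in\mathcal V_j$ be homogeneous with $2j\le n-2$. Then the first variation $\dot A(H_j)$ of the Schouten tensor of $e^{-2t}(dt^2+e^{\eps H_j}g_\theta)$ is not, on any annulus, a Hessian for the flat metric $e^{-2t}(dt^2+g_\theta)$.
\end{lemma}

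\begin{proof}
The first variation of $\Ric-(n-1)g$ along $g_{\eps H}$ has $tt$-component $0$, mixed part $\frac12\dv H'$, and tangential part $-\frac12(H''-(n-2)TH')+\dot E(H)$. Here $\dot E$ is the linearization of $\Ric-(n-2)g$ on $\mathbb S^{n-1}$. It equals $\Lambda H/2$ for the tensor type and $0$ for the vector type. Since $W=0$ for these types, (i) and (ii) follow.

For the scalar type write the correction as $W(t)Y$. Its equation and \eqref{eq:conf} give
\[
 \mathcal LW=-c_1\phi,\qquad u=\tfrac{n-1}{n-2}(\mathcal D+2S)W,\qquad
 \mathcal L=\partial_t^2-(n-2)T\partial_t-\Lambda+nS,
\]
with $c_1>0$. Using $T'=S$ and $S'=-2TS$, one checks that $\mathcal D\mathcal L=\mathcal N(\mathcal D+2S)$. This proves $\mathcal D\phi=-c\,\mathcal Nu$. Next,
\[
 2\mathcal N(e^{jt}\cosh t)=(j+s+1)(j-s-n+3)e^{(j+1)t}+(j-s-1)(j+s+n-3)e^{(j-1)t}.
\]
This system is triangular with nonzero diagonal, and $\mathcal De^{jt}\ne0$ for $j\ge s+2$. Hence the equation for $u$ has a solution of the stated form. It is the only solution that is bounded at $o$ and $O(e^{dt})$ at $\infty$, because $S^{-1}\mathcal N$ is the separated form of the invertible operator $\Delta-(n-2)$.

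The same formulas hold for the flat metric with $T=1$ and $S=0$. If $\dot A(H_j)+\nabla^2W=0$, they force $(j+s)(j-s-n+2)=0$, $j=0$, or $\mathcal De^{jt}=0$, according to the type. None of these is possible.
\end{proof}

\section{The second-order obstruction}

For $H\in\mathcal V_d$ with $2d\le n-4$, put
\[
 \Sigma_H=-J_2+\tau|B|^2,\qquad \K(H)=\lim_{t_0\to\infty}\int_{\{t<t_0\}}T\,\Sigma_H\,dv_{\Sn}.
\]
Let $\ddot J(H)$ be the coefficient of $\eps^2$ in $J_{g_{\eps H}}$. Averaging the trace of \eqref{eq:conf} gives
\begin{equation}\label{eq:meanS}
 \ol{\Sigma_H}=-\ol{\ddot J(H)}+\ol{\tau|B|^2+nW^2+\tfrac{n-2}2|dW|^2}.
\end{equation}
The first term is integrable, so $\K(H)\in(-\infty,+\infty]$, and $\K(H)$ is finite if $2d<n-4$.

If $H$ is divergence-free, then $W=0$, and the scalar curvature of $e^{\eps H}$ on $\mathbb R^n$ is $-\frac{\eps^2}4|\partial H|^2+O(\eps^3)$ \cite{B}. With Lemma~\ref{lem:first}(i) this gives
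\begin{equation}\label{eq:TT}
 8(n-1)\Sigma_H=|\nabla H|^2+\frac{2(k-1)}{(n-2)^2}|\Delta H|^2,
\end{equation}
where $\nabla$ and $\Delta$ act on the Cartesian components of $H$ as functions on $\Sn$.

The form $\K$ will be expressed through the integrals
\[
 \HH_m(\chi)=\int_{\mathbb R}T\cosh^{-2m}t\;\chi(t)^2\,dt.
\]

\begin{lemma}[Moment forms]\label{lem:hankel}
Let $\chi=e^{jt}p(e^{2t})\ne0$, where $j\ge3$, $\deg p<D$, and $\HH_m(\chi)$ converges. Then $\HH_m(\chi)>0$ in each of the following cases: $D=1$; $D=2$ and $m<32$; $D=3$ and $m<17$; $D=4$ and $m\le13.5$; $D=5$ and $m\le13$.
\end{lemma}

\begin{proof}
Since $Te^{2(j-3)t}\ge T$, we may take $j=3$. Then $\HH_m$ is a positive multiple of $\int_0^\infty(x-1)p(x)^2x^{m+2}(1+x)^{-2m-1}dx$. The $i$th leading minor of this form has the sign at $x=1$ of the $i$th orthogonal polynomial of the weight $x^{m+2}(1+x)^{-2m-1}$, normalized to equal $1$ at $x=0$. This is the Jacobi polynomial ${}_2F_1(-i,i+2-m;m+3;-x)$. For $i=1,\dots,5$ its values at $1$ are positive multiples of
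\[
 1,\qquad 32-m,\qquad 17-m,\qquad m^2-145m+1824,\qquad m^2-67m+706.\qedhere
\]
\end{proof}

\begin{lemma}[Reduction to one harmonic]\label{lem:types}
Let $2d<n-4$ and $m=n/2-1$. Suppose that $\HH_m$ and $\HH_{m-1}$ are positive on nonzero combinations of $e^{jt}$, $3\le j\le d$, with all $j$ of one parity. Then $\K(\phi Z)>0$ for every nonzero $\phi Z\in\mathcal V_d$, unless $Z$ is of tensor type and degree two.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the first variation of the Weyl tensor. We claim that
\begin{equation}\label{eq:two}
 -\int TJ_2=\frac1{2(n-1)}\int\langle B,H'\rangle,\qquad
 \int T|\mathcal W|^2=4(n-2)(n-3)\int T|B|^2.
\end{equation}
For the first identity, integrate
\[
 \dv(\Ric^\circ(X))=\tfrac{n-2}{2n}X(R)+\tfrac12\langle\Ric^\circ,L_Xg\rangle
\]
for $g^\eps$ and $X=\partial_t$, take the coefficient of $\eps^2$, and use $\dv X=-nT$ at $\eps=0$.

For the second, note that the first variation $\mathcal R$ of $\operatorname{Rm}-\frac12g\wedge g$ equals $\mathcal W+B\wedge g$ and satisfies the second Bianchi identity. Hence the Lovelock tensor $\delta^{iabcd}_{jefgh}\mathcal R^{ef}_{ab}\mathcal R^{gh}_{cd}$ is divergence-free. Its trace is a nonzero multiple of $|\mathcal W|^2-4(n-2)(n-3)|B|^2$, and we pair it with $\nabla^2T=-Tg$. In both cases the boundary terms are $O(e^{(2d+4-n)t})$ and tend to zero.

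In a cylindrical frame, $\mathcal W$ is obtained from $H$ by an operator that commutes with translations in $t$. Therefore $\int T|\mathcal W|^2$ is a sum of terms $\HH_{m-1}(\chi)$, where each $\chi$ uses only the exponents of $\phi$. These exponents are at least three, so $\int T|B|^2\ge0$.

By Lemma~\ref{lem:first} and integration by parts, $\int\langle B,H'\rangle$ is a positive multiple of $\HH_m(\phi')+\Lambda\HH_m(\phi)$ for the tensor type, and of $\HH_m(\phi')$ for the vector type.

For the scalar type put $P=\cosh^{2-n}t$. The tensor $PB$ is trace-free and divergence-free on the cylinder. Eliminating its mixed part from the two divergence equations gives $P\int_{\mathbb S^{n-1}}\langle B,Z\rangle=\mathcal D(Pu)\int_{\mathbb S^{n-1}}Y^2$. So $\int\langle B,H'\rangle$ is a positive multiple of
\begin{align*}
 -\int Pu\,(\mathcal Nu)'\,dt&=\frac{n-2}2\int TP\bigl(u'^2+\Lambda u^2+2(n-2)Su^2\bigr)\,dt\\
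 &=\frac{n-2}2\bigl[\HH_{m-1}(\chi')+(\Lambda+n-3)\HH_{m-1}(\chi)+(n-3)\HH_m(\chi)\bigr].
\end{align*}
Here $u=\chi\cosh t$, and the exponents of $\chi$ are at least $s+1\ge3$. In all three cases $\int\langle B,H'\rangle>0$.
\end{proof}

For $n'\in\{n,n-1\}$, let $x'$ denote the last $n'$ coordinates of $x$. Fix a nonzero algebraic Weyl tensor $\mathsf W$ on $\mathbb R^{n'}$, and put
\begin{equation}\label{eq:Hc}
 Q_{ab}=\mathsf W_{apbq}x'_px'_q,\qquad H(c)=\sum_{a=1}^Dc_a|x'|^{2a-2}Q\in\mathcal V_{2D}.
\end{equation}
These fields are divergence-free. For $n'=n$ they are exactly the terms of tensor type and degree two.

\begin{proposition}[Sign of the obstruction]\label{prop:sign}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $n<N(k)$ and $d=\lfloor(n-2k)/2\rfloor$, then $\K(H)>0$ for all nonzero $H\in\mathcal V_d$.
\item Under the hypothesis of Theorem~\ref{thm:many}, $\K(H(c))<0$ for some $c$, with $n'=n$ and $4D<n-2k$.
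\item In the remaining cases with $n\ge N(k)$, we have $k\ge7$ and $n=2k+4D$ with $D\in\{2,3,4\}$. Then $\K(H(c))<0$ for some $c$, with $n'=n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (a), the equality $2d=n-4$ can occur only for $k=2$. If it does and $H_d\ne0$, Lemma~\ref{lem:first} shows that $B$ has exact order $e^{dt}$. Then $\K(H)=+\infty$ by \eqref{eq:meanS}. If $H_d=0$, we lower $d$ by one.

So let $2d<n-4$ and $D=\lfloor d/2\rfloor$. The inequality $n<N(k)$ leaves these possibilities: $D\le1$; $D=2$, $n\le62$; $D=3$, $n\le34$; $D=4$, $n\le28$; $D=5$, $n\le26$. Lemmas~\ref{lem:hankel} and~\ref{lem:types} apply in each case. By $O(n)$-invariance, distinct harmonics are $\K$-orthogonal. It remains to find the sign of $\K(H(c))$. This is done in Appendix~A, which also proves (b) and (c).
\end{proof}

\section{Compactness}

We prove Theorem~\ref{thm:sharp}(i). We may assume that $g$ is admissible. If $e^{-2w}g$ is a solution, then $e^{-2w}\ge F(g)$ at a minimum of $w$. By (E), it therefore suffices to bound $\min w$ from below. Suppose that there are solutions $g_i$ for which this minimum tends to $-\infty$ and is attained at points $x_i\to p$.

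Choose conformal normal coordinates at $x_i$ \cite{LP,Gu}, with bounds uniform in $i$. Thus a conformal multiple $(1+O(r^2))g$ equals $e^h$ on a fixed ball $B_\rho$, where $\tr h=0$ and $h(x)x=0$. Along a subsequence these metrics converge smoothly to a conformal normal metric $g^\infty=e^{h^\infty}$ at $p$. We omit the index $i$ from $h$ and from the quantities below.

Put $t=\log(r/\lambda)$ and $t_\rho=\log(\rho/\lambda)$, and write $g_i=e^{-2w}g_h$. We choose $\lambda\to0$ so that $w(o)=0$. Then also $dw(o)=0$. By (E) and (L), $w\to0$ smoothly on compact subsets of $\Sn\setminus\{\infty\}$.

Let $d=\lfloor(n-2k)/2\rfloor$, let $h_j$ be the Taylor terms of $h$, and put
\[
 \eps=\lambda^{d+3/4}+\sum_{j=2}^d|h_j|\lambda^j.
\]
Along a subsequence, $h(\lambda\,\cdot)/\eps\to H\in\mathcal V_d$. For $0\le t\le t_\rho$ we have
\begin{equation}\label{eq:hbound}
 \|h\|\le C(\eps e^{dt}+r^{d+1})\le C\eps e^{(d+1)t}.
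\end{equation}

We also use the flat normalization
\[
 g_i=4e^{-2\xi-2t}(dt^2+e^hg_\theta),\qquad \xi=w+\log(1+e^{-2t}),\qquad \zeta=\ol\xi.
\]

\begin{lemma}[Inequalities for spherical means]\label{lem:means}
Let $\beta=\frac{n-2k}{2k}$ and $A=A_{g_i}$, and take norms and traces in $dt^2+e^hg_\theta$. Then
\begin{gather}
 \ol{\tr A+\tfrac{n-2}2|d\xi|^2}=\zeta''-(n-2)\zeta'+O(\|h\|^2),\label{eq:m1}\\
 \zeta'\le C\|h\|^2,\qquad \zeta''-2\beta\zeta'\ge-C\|h\|^2.\label{eq:m2}
\end{gather}
\end{lemma}

\begin{proof}
The trace and the $tt$-component of the Schouten tensor of $e^{-2t}(dt^2+e^hg_\theta)$ have means $O(\|h\|^2)$. So \eqref{eq:conf} gives \eqref{eq:m1}. With $a_1=A_{tt}$ and $a_2=(\tr A-A_{tt})/(n-1)$, it also gives
\[
 \ol{a_1}=\zeta''+\zeta'+\ol{\xi'^2-\tfrac12|d\xi|^2}+O(\|h\|^2),\qquad
 \ol{a_2}=-\zeta'-\tfrac1{n-1}\ol{\xi'^2+\tfrac{n-3}2|d\xi|^2}+O(\|h\|^2).
\]
Average $A$ over rotations of the tangential space. By convexity, $\operatorname{diag}(a_1,a_2,\dots,a_2)\in\Gamma_k$. Hence $a_2>0$ and $a_1+(1+2\beta)a_2>0$. The gradient terms in both combinations are nonpositive, and \eqref{eq:m2} follows.
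\end{proof}

\begin{lemma}[Linear response]\label{lem:response}
We have $w/\eps\to W_H$ in $C^2_{\rm loc}(\Sn\setminus\{\infty\})$.
\end{lemma}

\begin{proof}
Put $\eps_*=\eps+\sup_{y\ge\delta}|w|$ and $v=1-e^{-(n-2)w/2}$. Since $J_{g_i}\ge n/2$, the scalar curvature equation gives
\[
 \Delta_{g_h}v+C_0v\ge-C|J_{g_h}-\tfrac n2|\ge-C\eps y^{-2}\omega
\]
on $\{v>0,\ y\le\delta\}$. By \eqref{eq:omega}, $v/\omega\le C\eps$ at a positive interior maximum of $v/\omega$. On $y=\delta$ we have $v/\omega\le C\eps_*$. At $t=t_\rho$ we have $v/\omega\le C\lambda^\gamma\le C\eps$, because $v\le1$. Thus $v\le C\eps_*\omega$ everywhere.

On compact sets, the equation $F(g_i)=1$ can be written as a linear equation for $w$ with right-hand side $1-F(g_h)=O(\eps)$ and with operator tending to $\frac2n(\Delta+n)$. By the upper bound just proved and the Harnack and Schauder estimates, $w/\eps_*$ is locally bounded in $C^{2,\alpha}$. Pass to a subsequence, and put $H_*=\lim h(\lambda\,\cdot)/\eps_*$ and $V=\lim w/\eps_*-W_{H_*}$.

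Then $(\Delta+n)V=0$ away from $\infty$, and $V\le C\omega$. The mean $\ol V$ is a multiple of $T$, so $\ol{|V|}\le C\omega$. Since $\gamma<n-2$, the singularity is removable, and $V$ is a first spherical harmonic. It vanishes to second order at $o$, so $V=0$.

If $\eps_*/\eps\to\infty$, then $H_*=0$ and $w/\eps_*\to0$, contrary to the definition of $\eps_*$. Hence $\eps_*\le C\eps$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(i)]
\emph{Step 1: the flux.} The trace of \eqref{eq:conf} gives the exact identity
\begin{equation}\label{eq:exact}
 (\Delta+n)\ol w=\ol{\tfrac n2-J_{g_h}}+\ol{(J_{g_i}-\tfrac n2)e^{-2w}+\tfrac n2(e^{-2w}-1+2w)+\tfrac{n-2}2|dw|^2}.
\end{equation}
The last three terms are nonnegative, and the first is at least $-CS^{-1}\|h\|^2$. Define
\[
 \mathfrak F=\cosh^{2-n}t\,(T\ol w'-S\ol w),\qquad\text{so that}\qquad \mathfrak F'=T\cosh^{-n}t\,(\Delta+n)\ol w,\quad \mathfrak F(-\infty)=0.
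\]
By Lemma~\ref{lem:response}, \eqref{eq:taylor} and \eqref{eq:meanS}, for each fixed $t_0\ge1$,
\[
 \eps^{-2}\mathfrak F(t_0)\longrightarrow|\mathbb S^{n-1}|^{-1}\int_{\{t<t_0\}}T\,\Sigma_H.
\]
For $t_0\le t\le t_\rho$ we drop the nonnegative terms in \eqref{eq:exact}. By \eqref{eq:hbound} and $2d\le n-4$,
\begin{equation}\label{eq:flux}
 \mathfrak F(t)\ge\mathfrak F(t_0)-C\eps^2e^{-t_0}-C\lambda^{2d+2}|\log\lambda|.
\end{equation}
The last term is $o(\eps^2)$.

Suppose that $H\ne0$. By Proposition~\ref{prop:sign}(a), we can fix $t_0$ so that $\mathfrak F\ge c\eps^2$ on $[t_0,t_\rho]$. Then $\ol w/T$ is increasing there, and
\[
 \ol w'(t_\rho)\ge c\eps^2\lambda^{2-n}-o(1)\to\infty,
\]
because $\eps^2\ge\lambda^{n-5/2}$. This contradicts the first inequality in \eqref{eq:m2}. Hence $H=0$, and
\begin{equation}\label{eq:small}
 \eps\le C\lambda^{d+3/4},\qquad \eps^2=o(\lambda^{n-2k}),\qquad \mathfrak F\ge-C\eps^2\ \text{ on }[1,t_\rho].
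\end{equation}

\emph{Step 2: crossing the neck.} Define $t_1$ by $e^{-nt_1}=\eps^2$. Then $t_1\to\infty$ and $\lambda e^{t_1}\to0$. Integrating $(\ol w/T)'=T^{-2}\cosh^{n-2}t\;\mathfrak F$ and using \eqref{eq:small}, we get
\[
 \zeta(t_1)\ge-o(1),\qquad \zeta'(t_1)\ge-Ce^{-2t_1}.
\]
Let $l$ be the order of vanishing of $h^\infty$ at $p$, or $n$ if that order is larger. By \eqref{eq:small}, $l\ge d+1$, and $\|h\|\le o(1)r^{d+3/4}+Cr^l$ on $[t_1,t_\rho]$. Both exponents exceed $\beta$. Integrating the second inequality in \eqref{eq:m2} therefore gives
\[
 \zeta'(t)\ge-Ce^{2\beta(t-t_1)-2t_1}-o(1)r^{2\beta}-Cr^{2l}.
\]
Since $2\beta+2=n/k$, the first term equals $-C(\eps^2\lambda^{2k-n})^{1/k}r^{2\beta}=-o(1)r^{2\beta}$. We integrate once more, and we also use the first inequality in \eqref{eq:m2}. For fixed $r$ this yields
\begin{equation}\label{eq:zeta}
 \zeta\ge-Cr^{2l}-o(1),\qquad|\zeta'|\le Cr^{2l}+o(1).
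\end{equation}

\emph{Step 3: the case $2l\le n-2$.} Test \eqref{eq:m1} against a cutoff in $t$, and use \eqref{eq:zeta} and $|A|<\tr A$. On a unit slab at radius $r$, we find $\int(|A|+|d\xi|^2)\le Cr^{2l}+o(1)$. By \eqref{eq:conf},
\[
 A=\dot A(h)+\nabla^2\xi+O(\|h\|^2+|d\xi|^2),
\]
with the flat Hessian. Divide by $r^l$, let $i\to\infty$, and then let $r\to0$. On a fixed annulus, $\dot A(h^\infty_l)$ is then an $L^1$ limit of Hessians, and hence a Hessian. Since $h_l^\infty\ne0$, this contradicts Lemma~\ref{lem:first}.

\emph{Step 4: the case $2l>n-2$.} Let $G\sim r^{2-n}$ be the Green's function of the conformal Laplacian of $g^\infty$ at $p$. Put $\xi_G=-\frac2{n-2}\log(r^{n-2}G)$.

The metric $g_i$ has scalar curvature at least $n(n-1)$. In Green's representation of its conformal factor, keep only the contribution of $B_{R\lambda}$, and let $i\to\infty$ and then $R\to\infty$. This gives $\xi\le\xi_G+o(1)$ for fixed $r$. By \eqref{eq:zeta}, $\ol{\xi_G}\ge-Cr^{2l}$.

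On the other hand, the conformal Laplacian of $r^{2-n}$ is $O(r^{l-n})$. Hence $\xi_G=O(r^{l'})$, together with its cylindrical derivatives, for some $l'>(n-2)/2$. So (M) applies. Since $h^\infty$ is tangential and trace-free, it does not contribute to the mass integral. The mass is therefore a positive multiple of $-\lim_{r\to0}r^{2-n}\ol{\xi_G}\,'$. Thus $\ol{\xi_G}\le-cr^{n-2}$ for small $r$, which is impossible because $2l>n-2$.
\end{proof}

\section{Metric perturbations and barriers}

From now on $n\ge N(k)$, and $d=2D$ with $D$ as in Proposition~\ref{prop:sign}. We call case (b) of that proposition \emph{subcritical} and case (c) \emph{critical}.

Let $\psi_0=T$ and $\psi_a=\theta_a/\cosh t$, $1\le a\le n$, be the first harmonics of $\Sn$. Put $\K_a(H)=\int\psi_a\Sigma_H$. In the critical case, all data will be invariant under $(x_1,x')\mapsto(x_1,-x')$. We then work only with invariant functions, and only the indices $a=0,1$ are used.

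\begin{lemma}[A transversal family]\label{lem:family}
There is an affine family $b\mapsto H^b\in\mathcal V_d$ of divergence-free fields such that $H^0=H(c)\neq0$, the difference $H^b-H^0$ has degree at most three, and the map $b\mapsto(\K_a(H^b))_a$ vanishes at $0$ with invertible differential $\mathsf M$.
\end{lemma}

\begin{proof}
For $e\in\mathbb R^n$ put
\[
 G_e=(e\cdot x)Q-\tfrac1{n+1}\bigl(|x|^2\partial_eQ+x\otimes Qe+Qe\otimes x\bigr).
\]
The Weyl symmetries show that $G_e\in\mathcal V_3$ is harmonic and divergence-free. Integration by parts on $\mathbb S^{n-1}$ gives
\begin{equation}\label{eq:G}
 \int(e\cdot\theta)\langle Q,G_e\rangle=\frac1{2(n+1)}\int\bigl((n-2)(e\cdot\theta)^2+|e|^2\bigr)|Q|^2>0\qquad(e\ne0).
\end{equation}
Set $H^b=H(c)+b_0Q+G_e$ with $e=(b_1,\dots,b_n)$. In the critical case take $e=b_1e_1$, so that $G_e=b_1x_1Q$.

By parity, $\K_a(H(c))=0$ for $a\ge1$, and $\mathsf M$ is block diagonal. We use \eqref{eq:TT} and $2\,\partial Q\cdot\partial G_e=\Delta_{\mathbb R^n}\langle Q,G_e\rangle$. They show that the block of $\mathsf M$ with indices $a\ge1$ is $L(c)$ times the invertible matrix $\int\theta_a\langle Q,G_{e_j}\rangle$, where $L$ is linear in $c$. When $H(c)=Q$, both terms of \eqref{eq:TT} contribute positively, so $L(1,0,\dots,0)>0$.

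Start from a vector $c$ with $\K(H(c))<0$, and vary $c_1$. Since $\K(Q)>0$, the resulting quadratic has two simple zeros. At least one of them has $L(c)\ne0$, and we take that one.
\end{proof}

\medskip\noindent\textbf{The background metric.}
In the subcritical case we first make the given admissible metric round near a point. In normal coordinates, interpolate between it and the round metric with a cutoff that depends on $\log r/\log r_0$ and varies on $[r_0^2,r_0]$. The two metrics differ by $O(r^2)$. Hence, as $r_0\to0$, the new Schouten tensor is a convex combination of the two old ones up to $o(1)$, and so it is admissible. Call this metric $g_*$. It equals $\Omega^2dx^2$ on a coordinate ball. In the critical case, $g_*=\Omega^2dx^2$ is the round metric of $\Sn$.

Fix a cutoff $\eta$ equal to $1$ on $[0,1]$ and supported in $[0,2)$. A \emph{cluster} consists of disjoint balls $B_{2\rho}(p_j)$, $1\le j\le\ell$, a scale $\lambda$, and parameters $b_j$ in a small closed ball $\mathfrak B$. Near $p_j$ put $r=|x-p_j|$ and $t=\log(r/\lambda)$.

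\emph{Subcritical case.} Choose $\beta<\frac{n-2k}{2k}$ and $\gamma<n-2$ so close to these bounds that $q:=\beta(\gamma+2)/(1+\beta)$ satisfies $2d<q<n-2k$. Choose $\alpha\in(2d,q)$ with $n(2\alpha/q-1)>\alpha$. Put $\eps=\lambda^{\alpha/2}$ and $\mu=0$. On $B_{2\rho}(p_j)$ let
\[
 g=\Omega^2e^h,\qquad h=\eps\,\eta(r/\rho)\,H^{b_j}\bigl((x-p_j)/\lambda\bigr).
\]

\emph{Critical case.} Let $\ell=1$, and let $p_1$ lie on the $x_1$-axis with $|p_1|+2\rho\le1$. Put $\beta=\frac{n-2k}{2k}=d/k$ and $\eps=\mu\lambda^d$, where $\mu>0$ is small and fixed. Let
\[
 g=\Omega^2e^h,\qquad h=\mu\,\eta(|x|)H^0_d(x)+\eps\,\eta(r/\rho)\,(H^{b_1}-H^0_d)\bigl((x-p_1)/\lambda\bigr).
\]
The first term is the same for all clusters. Recall that $H^0_d$ does not depend on $x_1$.

In both cases $h=\eps H^{b_j}((x-p_j)/\lambda)$ on $B_\rho(p_j)$. The term that contains $\eta(r/\rho)$ tends to zero in $C^\infty$ as $\lambda\to0$.

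Outside these balls, $g$ will contain other clusters. We use only that $g$ lies in a fixed bounded set of $C^5$, that $g^{-1}A_g$ lies in a fixed compact subset of $\Gamma_k$, and, in the critical case, that $h$ is supported in $\{|x|\le2\}$ and
\begin{equation}\label{eq:crit}
 |\partial^ih|\le C\mu r^{d-i}\qquad(i\le2,\ r\ge\lambda).
\end{equation}
Here $C$ is independent of $\mu$ and of the cluster. All statements for small $\lambda$ below are uniform in such $g$ and in the $b_j$.

Put $U=2\lambda\,\Omega^{-1}(\lambda^2+r^2)^{-1}$, so that $U^2g=g_h$ on $B_\rho(p_j)$. Let $\eta_\rho=\eta(r/\rho)$ near each $p_j$ and $\eta_\rho=0$ elsewhere in the subcritical case, and let $\eta_\rho\equiv1$ in the critical case. Our reference metric is
\[
 \hat g=V^2g,\qquad V^\beta=\eta_\rho U^\beta+(1-\eta_\rho)\lambda^\beta.
\]
The \emph{core} $\mathcal C$ is the union of the $\ell$ sets $\{y\ge\delta\}$, where $\delta<e^{-1}$ is small and fixed.

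\begin{lemma}[Barriers]\label{lem:barrier}
Let $K$ be large, $\kappa=K\eps^2$, and $\lambda$ small. There are continuous functions $\Phi_-:M\to(0,\infty)$ and $\Phi_+:M\to(0,\infty]$, independent of $g$ and the $b_j$, with the following properties. The constants $c$ and $C$ do not depend on $K$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On $\mathcal C$ the functions $\Phi_\pm$ are smooth, $c\kappa\le\Phi_\pm\le C\kappa$, $F(e^{2\Phi_-}\hat g)\ge1-C\kappa$, and $\frac2nJ_{e^{-2\Phi_+}\hat g}\le1+C\kappa$.
\item Off $\mathcal C$, the function $\Phi_-$ is locally the minimum of at most two smooth functions $\Phi$. Wherever $\Phi=\Phi_-$, the metric $e^{2\Phi}\hat g$ is admissible and $F(e^{2\Phi}\hat g)\ge e^{c\kappa}$. Where $\Phi_+$ is finite, it is smooth and $\frac2nJ_{e^{-2\Phi_+}\hat g}\le e^{-c\kappa}$.
\item On the sets $\{\kappa\omega\le\frac12\}$ we have $\Phi_\pm\le C\min\{1,\ \kappa\omega+\mu\eps^2y^{2-n}\}$. The rest of $M$ has volume $o(\eps^2)$ for $e^{2\Phi_-}\hat g$.
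\end{enumerate}
\end{lemma}

\begin{proof}
On $B_\rho(p_j)\cap\{y\le\delta\}$ put $E=\hat g^{-1}A_{\hat g}-\frac12I$. Since $h$ is divergence-free, \eqref{eq:gh} gives
\begin{equation}\label{eq:E}
 |E|\le C\eps y^{-d-2},\qquad|\tr E|+|E|^2\le C\eps^2y^{-2d-4}\le CK^{-1}\kappa y^{-2}\omega.
\end{equation}
Here we used $2d+2\le n-3<\gamma$. On the core, $F(\hat g)$ and $\frac2nJ_{\hat g}$ are both $1+O(\eps^2)$. Thus (i) will be clear from the definitions.

\emph{Step 1: the upper barrier.} The set $\{\kappa\omega<1\}$ lies in $B_\rho(p_j)$ for small $\lambda$, because $\eps^2\gg\lambda^\gamma$. On this set put $u=1-\kappa\omega$ and $\Phi_+=-\frac2{n-2}\log u$. Elsewhere put $\Phi_+=+\infty$. For $y\le\delta$, \eqref{eq:omega} and \eqref{eq:E} give
\[
 u^{\frac{n+2}{n-2}}J_{e^{-2\Phi_+}\hat g}=\tfrac2{n-2}\kappa\Delta\omega+J_{\hat g}u\le\tfrac n2u^{\frac{n+2}{n-2}}-c\kappa y^{-2}\omega.
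\]
This proves the assertions about $\Phi_+$.

\emph{Step 2: the two pieces of the lower barrier.} Let $c_0$ be a small constant. For numbers $v_0$, $y_*$ and $\mathfrak m$, put $R=(v_0/U)^\beta$ and
\[
 e^{\beta\Phi_1}=V^{-\beta}(\eta_\rho U^\beta+v_0^\beta),\qquad
 \Phi_2=\kappa\omega+\mathfrak m\,\eta(y/\delta)\bigl(y^{2-n}-\tfrac12y_*y^{1-n}\bigr).
\]
Where $\eta_\rho=1$, we have $\Phi_1=\beta^{-1}\log(1+R)$. We link $v_0$ and $y_*$ by requiring $\max_{\{y=y_*\}}R=\beta c_0y_*^2/4$. Then $R\asymp y_*^2(y_*/y)^{2\beta}$ on $B_\rho\cap\{y\le\delta\}$.

In the subcritical case take $\mathfrak m=0$ and $\kappa y_*^{-\gamma-2}=c_0$. Then $v_0$ has order $\lambda^{2\alpha/q-1}$. Hence $\lambda\ll v_0$ and $v_0^n=o(\eps^2)$.

In the critical case take $v_0^\beta=C_2\mu\lambda^\beta$, with $C_2$ large and fixed, and $\mathfrak m=c_0y_*^n$. Then $\mathfrak m\asymp\mu^{k-2}\eps^2$, so $\mathfrak m\le\mu\eps^2$ for small $\mu$. Also $\kappa y_*^{-\gamma-2}\to0$.

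In both cases $\Phi_1<\Phi_2$ on $\{y=y_*\}$. Since $2\beta<\gamma$, we have $\Phi_2<\Phi_1$ on $\{y=Ly_*\}$ for a large constant $L$ independent of $\lambda$. Define $\Phi_-=\Phi_2$ on $\{y\ge Ly_*\}$, $\Phi_-=\min\{\Phi_1,\Phi_2\}$ on $\{y_*\le y\le Ly_*\}$, and $\Phi_-=\Phi_1$ on the rest of $M$. The bounds in (iii) follow from these formulas. The volume in (iii) is at most $C(\kappa^{n/\gamma}+v_0^n)=o(\eps^2)$.

\emph{Step 3: the function $\Phi_2$.} On $\{y_*\le y\le\delta\}$ put $X=\kappa y^{-2}\omega+\mathfrak my_*y^{-1-n}$. By \eqref{eq:omega}, and because $y^{2-n}$ is harmonic for the flat metric in the inverted coordinates,
\[
 -(\Delta+n)\Phi_2\ge cX.
\]
The $C^2$ norm of $\Phi_2$ at a point is $O(c_0)$, and its square is at most $Cc_0X$. Now \eqref{eq:taylor} and \eqref{eq:E} show that $e^{2\Phi_2}\hat g$ is admissible, with $F\ge1+cX$, provided $c_0$ is small and $K$ is large.

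\emph{Step 4: the function $\Phi_1$.} Where $\eta_\rho=1$, put $\varsigma=(1+R)^{-1}$. The metric $e^{2\Phi_1}\hat g$ equals $\varsigma^{-2/\beta}U^2g$. By \eqref{eq:conf}, its Schouten tensor is
\begin{equation}\label{eq:sum}
 \varsigma A_{U^2g}+(1-\varsigma)A_g+\mathfrak D,\qquad
 \mathfrak D=\varsigma(1-\varsigma)\bigl(\tfrac12|d\log U|^2g-(1+\beta)\,d\log U\otimes d\log U\bigr).
\end{equation}
The eigenvalues of $\mathfrak D$ are proportional to $(-1-2\beta,1,\dots,1)$. This vector lies in $\Gamma_k$ in the subcritical case. In the critical case it lies in $\partial\Gamma_k$ and has positive trace. Where $\lambda\ll r\ll1$ and $R\le1$, we have $|\mathfrak D|_{\hat g}\asymp Ry^{-2}$. We now work outside the sets $\{y>Ly_*\}$.

Consider the subcritical case. Where $R\le1$, we have $r\to0$ and $\eps y^{-d}=o(R)$. Indeed, the quotient of the two sides is comparable to a power of $y$, and it tends to zero both at $y=Ly_*$ and where $R=1$. So $\mathfrak D$ absorbs $E$, and superadditivity gives
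\[
 F\ge\varsigma^{2/\beta}(\varsigma+cRy^{-2})\ge1+c.
\]
Where $R\ge1$ and $r\le\rho$, we have $A_{U^2g}=\frac12U^2g+o(1)g$. The term $(1-\varsigma)A_g$ absorbs the error, so $F\ge cv_0^{-2}$. On the rest of $M$ the metric is $v_0^2(1+o(1))g$, with $o(1)$ measured in $C^2$, and the same bound holds.

Consider the critical case, and put $\tilde r=\min\{r,1\}$. Then $R\asymp C_2\mu\tilde r^{2\beta}$, which is small. By \eqref{eq:crit}, $A_{U^2g}=\frac12U^2g+O(\mu\tilde r^{d-2})g$. Since $2\beta\le d-2$, for large $C_2$ the tensor \eqref{eq:sum} is at least $\frac\varsigma2U^2g+cRg+\mathfrak D$. Where $U$ is below a small constant, this gives
\[
 F\ge\varsigma^{2/\beta}(\varsigma+cRU^{-2})\ge1+cR.
\]
Elsewhere $r\le C\lambda^{1/2}$. The function $z\mapsto F(\frac\varsigma2I+z\,\hat g^{-1}\mathfrak D)$ is concave and nondecreasing, and its derivative at $0$ is $\frac2n\tr_{\hat g}\mathfrak D$. Hence
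\[
 F\ge\varsigma^{2/\beta}\bigl(\varsigma+c\min\{Ry^{-2},1\}\bigr)\ge1+cR.
\]
Finally $R\ge cy_*^2\gg\kappa$ in this region. This proves (ii).
\end{proof}

\section{Fixed-point argument and completion}

\begin{lemma}[A monotone problem]\label{lem:mono}
For $z\in C^3(M)$ there is a unique $w\in C^{4,1/2}(M)$ such that $e^{-2w}\hat g$ is admissible and
\begin{equation}\label{eq:mono}
 F(e^{-2w}\hat g)=e^{3(w-z)}.
\end{equation}
It depends continuously on $(z,g)$, and it is bounded in $C^{4,1/2}$ when $z$ is bounded in $C^3$. If $-\Phi_-\le z\le\Phi_+$, then each of the functions $f=w+\Phi_-$ and $f=\Phi_+-w$ satisfies
\begin{equation}\label{eq:comp}
 \min_Mf\ge-C\kappa,\qquad \min_Mf\ge\min\{c\kappa,\ \min_{\mathcal C}f\}.
\end{equation}
\end{lemma}

\begin{proof}
With $u=w-\log V$, the equation reads $F(g^{-1}A_{e^{-2u}g})=\varphi(x)e^u$, where $\varphi>0$. Evaluating at the extrema of $u$ bounds $|u|$, and (E) gives higher bounds. The linearization is invertible by the maximum principle. The continuity method, started at $u=0$, gives existence. Uniqueness again follows from the maximum principle, and continuous dependence from uniqueness and the bounds.

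At a minimum point of $w+\Phi_-$, let $\Phi$ be a smooth piece that equals $\Phi_-$ there. Then $w+\Phi$ has a local minimum, so $e^{3(w-z)}\ge e^{2(w+\Phi)}F(e^{2\Phi}\hat g)$. That is,
\[
 w+\Phi\ge3(z+\Phi)+\log F(e^{2\Phi}\hat g)\ge\log F(e^{2\Phi}\hat g).
\]
Lemma~\ref{lem:barrier} now gives \eqref{eq:comp}. For $\Phi_+-w$ the argument is the same, using $F\le\frac2nJ$.
\end{proof}

On the band $\{|t|\le1\}$ of the $j$th bubble, let $\mathfrak l_j(w)$ be the mean of $w$, and let $\mathfrak l_{j,a}(w)=\int w\psi_a/\int\psi_a^2$. Put $e_j=\eta(2|x-p_j|/\rho)$. With $w$ given by \eqref{eq:mono}, define
\[
 \Psi(z)=w-\sum_je_j\Bigl(\sum_a\mathfrak l_{j,a}(w)\psi_a+\tfrac32\mathfrak l_j(w-z)\Bigr).
\]
Let
\[
 \mathcal U=\{z\in C^3(M):-\Phi_-\le z\le\Phi_+,\ \|z\|_{C^3}\le R_0\}.
\]
This is a closed bounded convex set with $0$ in its interior.

\begin{proposition}[A priori estimate]\label{prop:apriori}
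For large $K$, small $\lambda$, and large $R_0=R_0(\lambda)$, the following holds. If $z\in\mathcal U$ and $z=\vartheta\Psi(z)$ with $0<\vartheta\le1$, then $\Psi(z)$ lies in the interior of $\mathcal U$. If $\vartheta=1$, then
\begin{equation}\label{eq:red}
 w-z=\sum_{j,a}e_j\mathfrak l_{j,a}(w)\psi_a,\qquad
 \eps^{-2}\mathfrak l_{j,a}(w)=-c_n\K_a(H^{b_j})+O(\mu)+o(1),
\end{equation}
where $c_n>0$. If in addition $w=z$, then
\begin{equation}\label{eq:vol}
 \Vol(e^{-2w}\hat g)=\ell|\Sn|-\eps^2\sum_j\Bigl(\int_{\Sn}\Sigma_{H^{b_j}}+O(\mu)+o(1)\Bigr).
\end{equation}
The terms $O(\mu)$ are uniform in $K$ and in the cluster.
\end{proposition}

\begin{proof}
\emph{Step 1: the limit equation.} Fix $K$, and consider any sequence with $\lambda\to0$. By \eqref{eq:comp}, $-\Phi_--C\kappa\le w\le\Phi_++C\kappa$. The relation $z=\vartheta\Psi(z)$ writes $w-z$ as $(1-\vartheta)w$ plus a combination of $e_j$ and $e_j\psi_a$ with coefficients $O(\kappa)$. So (E) applies to \eqref{eq:mono}, with no dependence on $R_0$.

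It follows that $w\to0$ in $C^{2,1/2}$ on compact subsets of each punctured sphere. By the Schauder estimates, a subsequence of $(w,z)/\eps^2$ converges there in $C^2$ to a pair $(W,Z)$. We may assume that $\vartheta$ and $b_j$ converge, and we omit $j$. By \eqref{eq:taylor},
\begin{equation}\label{eq:limit}
 (\Delta-\tfrac n2)W+\tfrac{3n}2Z=\Sigma,\qquad
 Z=\vartheta\Bigl(W-\sum_a\mathfrak l_a(W)\psi_a-\tfrac32\mathfrak l(W-Z)\Bigr),
\end{equation}
where $\Sigma=\Sigma_{H^b}$ away from $\infty$.

Lemma~\ref{lem:barrier}(iii) gives $|W|\le CK\omega+C\mu y^{2-n}$. Testing with cutoffs that shrink to $\infty$, and using $\gamma<n-2$, we see that \eqref{eq:limit} holds on all of $\Sn$ with
\[
 \Sigma=\Sigma_{H^b}+c_\infty\delta_\infty,\qquad|c_\infty|\le C\mu.
\]

\emph{Step 2: a bound independent of $K$.} Split all functions into spherical harmonics of degrees $0$, $1$ and $\ge2$ on $\Sn$. Then \eqref{eq:limit} becomes
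\begin{gather*}
 (\Delta-\tfrac n2+\tfrac{3n}2\vartheta)W_{\ge2}=\Sigma_{\ge2},\qquad Z_{\ge2}=\vartheta W_{\ge2},\\
 Z_1=-\vartheta\sum_a\mathfrak l_a(W_{\ge2})\psi_a,\qquad \tfrac{3n}2(Z_1-W_1)=\Sigma_1,\\
 Z_0=\vartheta\bigl(\tfrac1n\Sigma_0-\tfrac32(1-\vartheta)\mathfrak l(W_{\ge2})\bigr),\qquad \tfrac n2(3Z_0-W_0)=\Sigma_0.
\end{gather*}
The first operator is invertible on degrees $\ge2$, uniformly in $\vartheta\in[0,1]$. So $W$ and $Z$ are bounded in $L^1$ in terms of the total variation of $\Sigma$. Interior estimates give $|W|+|Z|\le C_1$ on the core, with $C_1$ independent of $K$.

Now fix $K\gg C_1$. For small $\lambda$, Lemma~\ref{lem:barrier}(i) and \eqref{eq:comp} give
\[
 -\Phi_-+c\kappa\le w\le\Phi_+-c\kappa\quad\text{on }M,\qquad|\Psi(z)-w|\le CC_1\eps^2<c\kappa.
\]
Thus $-\Phi_-<\Psi(z)<\Phi_+$.

The metric $e^{-2w}\hat g$ has positive scalar curvature. Hence $e^{-(n-2)w/2}$ is a positive supersolution for the conformal Laplacian of $\hat g$, and it is close to $1$ on $\mathcal C$. The weak Harnack inequality gives $w\le C(\lambda)$ on $M$. Then (E) gives $\|\Psi(z)\|_{C^3}\le C(\lambda)$, independently of $R_0$. We take $R_0$ larger than this bound.

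\emph{Step 3: the case $\vartheta=1$.} Applying $\mathfrak l_j$ to $z=\Psi(z)$ gives $\mathfrak l_j(w-z)=0$. This is the first identity in \eqref{eq:red}. In the limit,
\[
 (\Delta+n)W-\Sigma=\tfrac{3n}2\sum_a\mathfrak l_a(W)\psi_a.
\]
Testing with $\psi_a$ proves the second identity in \eqref{eq:red}. Testing with $1$ gives $n\int W=\int\Sigma_{H^b}+c_\infty$. By Lemma~\ref{lem:barrier}(iii) and dominated convergence, the volume equals $\ell|\Sn|-n\eps^2\sum_j\int W+o(\eps^2)$. This proves \eqref{eq:vol}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sharp}(ii) and~\ref{thm:many}]
Take first $\mathfrak B$ and then, in the critical case, $\mu$ so small that the following two conditions hold for small $\lambda$. The brackets in \eqref{eq:vol} are positive, which is possible by \eqref{eq:TT}. Whenever \eqref{eq:red} holds, the vector
\begin{equation}\label{eq:update}
 b_j+(c_n\mathsf M)^{-1}\bigl(\eps^{-2}\mathfrak l_{j,a}(w)\bigr)_a=O(|b_j|^2)+O(\mu)+o(1)
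\end{equation}
lies in the interior of $\mathfrak B$.

For each $\nu$ choose a cluster of $\ell_\nu$ balls, so that all balls are disjoint and shrink to one point. In the critical case take $\ell_\nu=1$, with center $2^{-\nu}e_1$ and $\rho=2^{-\nu-4}$. Choose $\lambda_\nu$ so small that Proposition~\ref{prop:apriori} applies, that $\ell_\nu\eps^2\le1/\nu$, and that the localized terms of this cluster have $C^{\nu+5}$ norm at most $c_*2^{-d\nu}$ for all parameters. Here $c_*$ is small, and $c_*\le\mu$ in the critical case.

Inserting all clusters gives a smooth metric $g$, which depends continuously on the whole sequence of parameters. It satisfies the assumptions of Section~5 for every cluster, including \eqref{eq:crit}.

Consider the convex set $\prod_\nu(\mathcal U_\nu\times\mathfrak B^{\ell_\nu})$ with the product topology. Map $z_\nu$ to the radial retraction of $\Psi(z_\nu)$ onto $\mathcal U_\nu$. Map each $b_j$ to the radial retraction onto $\mathfrak B$ of the left-hand side of \eqref{eq:update}. By Lemma~\ref{lem:mono}, this map is continuous and has relatively compact image. The Schauder--Tychonoff theorem gives a fixed point, and we let $g$ be the corresponding metric.

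At the fixed point, $z_\nu=\vartheta\Psi(z_\nu)$, with $\vartheta<1$ only if $\Psi(z_\nu)\notin\mathcal U_\nu$. So $\vartheta=1$ by Proposition~\ref{prop:apriori}. Then \eqref{eq:update} shows that the second retraction is inactive as well. Hence all $\mathfrak l_{j,a}(w)$ vanish, and $w=z_\nu$ by \eqref{eq:red}. By \eqref{eq:mono}, the metric $g_\nu=e^{-2w}\hat g$ solves \eqref{eq:main}. It is smooth by elliptic regularity.

The volume assertions follow from \eqref{eq:vol}, and, for each single ball, from Lemma~\ref{lem:barrier}(iii) with $\lambda_\nu$ small. The conformal factor at $p_j$ is comparable to $\lambda_\nu^{-1}$.

Finally, suppose that $g$ were locally conformally flat. Since its solutions blow up, it would be conformally round by \cite{LL1}. By (L), every solution would then have volume $|\Sn|$. This contradicts the volume assertion for large $\nu$.
\end{proof}

\appendix
\section{Coefficient formulas}

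We compute $\K$ on the fields \eqref{eq:Hc}. Put $\alpha_a=(a-1)(n'+2a)$, so that the flat Laplacian of $|x'|^{2a-2}Q$ is $2\alpha_a|x'|^{2a-4}Q$. In \eqref{eq:TT} insert $\Delta=\varrho^2\Delta_{\mathbb R^n}-(n-2)\varrho\,x\cdot\partial$, where $\varrho=(1+|x|^2)/2$. Then use the beta integral
\[
 \int_{\mathbb R^n}\frac{(|x|^2-1)|x'|^{2j}}{(1+|x|^2)^p}\,dx=C_{n,n'}\,(n+2j+1-p)\,\frac{\Gamma(\frac{n'}2+j)\,\Gamma(p-\frac n2-j-1)}{\Gamma(p)}
\]
with $p=n-1,n-2,n-3$. It follows that $\K(H(c))$ is a positive multiple of $\mathsf K(c)=\sum\mathsf K_{ab}c_ac_b$, where $\mathsf K=\mathsf K'+(k-1)\mathsf K''$ and, with $\sigma=a+b$,
\begin{align}
 \mathsf K'_{ab}&=\sigma\Pi_\sigma(4ab+2n'),\qquad \Pi_2=1,\qquad \frac{\Pi_{\sigma+1}}{\Pi_\sigma}=\frac{n'+2\sigma-2}{n-2\sigma-4},\label{eq:K1}\\
 \mathsf K''_{ab}&=\frac{4\sigma\Pi_\sigma}{n-2\sigma-4}\left[\frac{2(n-3)\alpha_a\alpha_b}{(n-2)(n'+2\sigma-4)}+n'(2\sigma+1)-2ab(n'-3)\right].\label{eq:K2}
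\end{align}
Every number below is a rounded value of a rational expression obtained from these two formulas.

Clearly $\mathsf K_{11}>0$. For $n'=n$, the form $\mathsf K''$ is a positive multiple of $\HH_{n/2-1}(\chi)$, where $\chi$ is the radial profile of $\Delta H/\cosh t$. The exponents of $\chi$ are $3,5,\dots,2D+1$. So, in the ranges of Lemma~\ref{lem:hankel}, $\mathsf K''$ is positive definite and $\mathsf K$ increases with $k$.

For $n'=n$ and $D=2$, the sign of $-\det\mathsf K$ is that of
\begin{equation}\label{eq:f}
 f=(n^2-54n+152)+\frac{2(n^3-66n^2+416n-672)}{(n-2)(n-12)}\,x+\frac{(n-66)(n-4)^2}{(n-2)(n-10)(n-12)}\,x^2,
\end{equation}
where $x=6(k-1)$.

\medskip\noindent\textbf{Proof of Proposition~\ref{prop:sign}(a).}
Here $n'=n$. The second leading minor of $\mathsf K'$ has the sign of $-(n^2-54n+152)$, and the third has the sign of $-(n^3-37n^2+246n-432)$. This settles $D=2$ for $n\le51$, and $D=3$ for $n\le29$.

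Let $D=2$ and $52\le n\le62$. Then $n\le2k+11$, so $x\ge3(n-13)$. For $n\le59$ we have $f\le447-0.16x^2$ and $x\ge117$. For $n\ge60$ we have $f\le648+6.5x-0.086x^2$ and $x\ge141$. In both cases $f<0$.

In the remaining cases it suffices, by monotonicity in $k$, to check the pairs $(n,k)$ below, where $k=1$ stands for $\mathsf K'$. We list the $D$th pivot, that is, the quotient of the $D$th leading minor by the preceding one. The earlier pivots are positive by the two minors above or by the table itself.
\[
\begin{array}{c|cc|cc|cc}
D&(n,k)&\text{pivot}&(n,k)&\text{pivot}&(n,k)&\text{pivot}\\\hline
3&(30,8)&730&(31,8)&454&(32,9)&302\\
3&(33,9)&132&(34,10)&20.4&&\\\hline
4&(21,1)&4.69\cdot10^5&(22,1)&1.50\cdot10^5&(23,1)&5.08\cdot10^4\\
4&(24,1)&1.40\cdot10^4&(25,2)&5.76\cdot10^4&(26,2)&1.53\cdot10^4\\
4&(27,4)&1.94\cdot10^4&(28,5)&3.06\cdot10^3&&\\\hline
5&(25,2)&2.59\cdot10^8&(26,2)&2.82\cdot10^5&&
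\end{array}
\]
The case $(26,2)$ decides the threshold for $\sigma_2$ and involves heavy cancellation. We therefore record its exact matrix:
\[
 9\mathsf K=\begin{pmatrix}
 1344&3465&9600&30600&117504\\
 3465&10365&35300&143820&736848\\
 9600&35300&152960&825860&5966592\\
 30600&143820&825860&6275448&71477316\\
 117504&736848&5966592&71477316&1702339200
 \end{pmatrix}.
\]

\medskip\noindent\textbf{Proof of Proposition~\ref{prop:sign}(b).}
Again $n'=n$. The following cases cover the range of Theorem~\ref{thm:many}.
\begin{enumerate}[leftmargin=2em]
\item $n=27$, $k\le3$. For $c=(10188,-7540,1603,-100,1)$ and $k=3$ we get $\mathsf K(c)\approx-2.9\cdot10^7$. The case $k=2$ follows by monotonicity, and it also appears in \cite{DLW}.
\item $n=28$, $k\le4$. For $c=(116,-86,18,-1)$ and $k=4$ we get $\mathsf K(c)\approx-1.64\cdot10^3$. Smaller $k$ follow by monotonicity.
\item $n\ge29$, $n\ge2k+17$. Take $c=(96,-72,16,-1)$ and $n=30+2z$. Then
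\[
 \mathsf K'(c)=-\frac{32(z+16)P_6(z)}{\prod_{i=6}^{11}(z+i)},\qquad
 \mathsf K''(c)=-\frac{96(z+16)P_7(z)}{(z+14)\prod_{i=5}^{11}(z+i)},
\]
where
\begin{align*}
 P_6&=39z^6+2630z^5+44854z^4+475120z^3+2554811z^2+7819530z+9061416,\\
 P_7&=39z^7+2839z^6+54826z^5+573092z^4+4267813z^3\\
 &\qquad+12540253z^2+35514186z+2301480.
\end{align*}
Both forms are negative for $n\ge30$. For $n=29$ we have $\mathsf K'(c)<-12500$, $\mathsf K''(c)<1400$ and $k\le6$.
\item $35\le n\le62$, $n\ge2k+13$. Take $c=(36,-25,4)$. Evaluation gives $\mathsf K'(c)<-1600\,\Pi_3$ throughout. It also gives $\mathsf K''(c)<96\,\Pi_3$ for $n\le36$, where $k\le12$, and $\mathsf K''(c)<0$ for $n\ge37$.
\item $n\ge63$, $n\ge2k+9$. For $n\ge66$, all coefficients in \eqref{eq:f} are nonnegative and the first is positive. For $n=63,64,65$, the function $f$ is concave in $x$ and positive at $x=0$ and at $x=3(n-11)$. So $\det\mathsf K<0$.
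\end{enumerate}

\medskip\noindent\textbf{Proof of Proposition~\ref{prop:sign}(c).}
Now $n'=n-1$ and $n=2k+4D$.
\begin{enumerate}[leftmargin=2em]
\item $D=4$ and $n=30,32,34$. For $c=(96,-72,16,-1)$, the values of $\mathsf K(c)$ are approximately $-7.3\cdot10^3$, $-1.7\cdot10^4$ and $-2.4\cdot10^4$.
\item $D=3$ and $n=36,38,\dots,62$. For $c=(36,-25,4)$, the bounds in item (4) above hold for these $n$ as well, and they give $\mathsf K(c)<0$.
\item $D=2$ and $n\ge64$. The sign of $-\det\mathsf K$ is that of
\[
 n^4-81n^3+1220n^2-5960n+8872.
\]
This is positive, because $n^2-81n+1220\ge132$ and $132n>5960$.
\end{enumerate}

\end{document}
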